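\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{lm}[teo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\De}{\Delta}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Convex polygons with a stationary hot spot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

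\begin{abstract}
A convex heat conductor with constant initial temperature and grounded boundary has a single hot spot at each time. We prove that the hot spot of a convex polygon stays at rest if and only if the polygon is invariant under a nontrivial rotation. This establishes the conjecture of Chamberland and Siegel, which goes back to a question of Klamkin, for all polygons, with no restriction on the angles or on the number of sides. The proof expands the gradient of the temperature into diffracted waves and uses alien derivations to control the cancellations among them.
\end{abstract}
\maketitle

\section{Introduction}

A bounded convex conductor $\Om\subset\R^N$ is heated to temperature $1$, and from then on its boundary is held at temperature $0$. The temperature solves
\begin{equation}\label{heat}
u_t=\De u\ \text{ in }\Om\times(0,\infty),\qquad u=1\ \text{ on }\Om\times\{0\},\qquad u=0\ \text{ on }\pa\Om\times(0,\infty).
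\end{equation}
Since $u(\cdot,t)$ is analytic and log-concave \cite{BL}, it has exactly one critical point. This is its maximum point $x(t)$, the {\it hot spot}. Brasco, Magnanini and Salani \cite{BMS} confined the whole curve $x(t)$ to a set built from reflections, the heart of $\Om$, and noted that the hot spot is {\it stationary} when the heart is a point. We are concerned with the converse problem: which conductors have a hot spot that does not move?

Klamkin \cite{Kl} conjectured that they are centrally symmetric. Gulliver and Willms \cite{GW} and Kawohl \cite{Ka} pointed out that other symmetries have the same effect, as the equilateral triangle shows. Chamberland and Siegel \cite{CS} then conjectured that $\Om$ must be invariant under a group of isometries whose only common fixed point is the hot spot. In the plane this means invariance under a nontrivial rotation. Magnanini and Sakaguchi proved the conjecture for triangles and quadrangles \cite{MS1}, and for pentagons and hexagons circumscribed about a circle \cite{MS2}; see also the survey \cite{Ma}. We prove it for every polygon (Theorem \ref{main}):
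\begin{quote}
{\it the hot spot of a convex polygon is stationary if and only if the polygon is invariant under a nontrivial rotation.}
\end{quote}
Curved boundaries and dimensions $N\ge3$ are not treated here.

The earlier proofs use the first signals that reach the hot spot from the nearest sides and vertices. For many sides this is not enough, since a sum of unit vectors can vanish without any symmetry. We use all the signals. The Laplace transform of $\nabla u$ at the hot spot is a sum over billiard paths broken at vertices, and stationarity forces the paths of each given length to cancel (Section \ref{sec:waves}). The difficulty is that unrelated paths may have the same length, and that rational angles produce many relations among their contributions.

Section \ref{sec:sym} settles polygons with very special angles and reduces the others to finding a hidden rotation, that is, a symmetry of the unfolded billiard. In Section \ref{sec:sep} we separate paths of equal length by means of the Stokes phenomenon, and obtain identities for the operators that carry a direction from one vertex to another. These identities produce the hidden rotation in Section \ref{sec:rat} when all angles are rational multiples of $\pi$, and in Section \ref{sec:irr} otherwise.

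Several tools are borrowed. The sum over paths iterates Sommerfeld's solution for a wedge; an exact expansion of this kind is due to Hannay and Thain \cite{HT}, and we prove the version we need. Alien derivations are due to \'Ecalle. Summing chains of Cauchy kernels by a Riemann--Hilbert problem is familiar from \cite{CV}. We also use the minimal quotient of a translation surface \cite{Mo,AW} and Laurent's theorem on finitely generated subgroups of tori \cite{La}.

\section{Diffracted waves}\label{sec:waves}

From now on $\Om\subset\R^2=\C$ is an open convex polygon containing $0$. ``Stationary'' means that $\nabla u(0,t)=0$ for all $t>0$.

\subsection{Preliminaries}
Glue $\Om$ to its mirror image to obtain a flat sphere $S$, oriented like $\Om$. Let $\iota$ exchange the two copies, and let $\chi=1$ on $\Om$ and $\chi=-1$ on $\iota\Om$. The cone angle at $P\in S$ is $2\al_P$, where $\al_P$ is the interior angle at a vertex and $\pi$ elsewhere. Put $a_P=\pi/\al_P$. A vertex is {\it diffractive} if $a_P\notin\Z$, and {\it rational} or {\it irrational} according as $a_P$ is.

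A {\it frame} is a pair $y=(P,\theta)$, where $\theta\in\R/2\al_P\Z$ is a direction at $P$. At a vertex, $\Om$ corresponds to $0<\theta<\al_P$; at the origin, $\theta$ is the polar angle. On the set $Y$ of frames let
\[
R_t(P,\theta)=(P,\theta+t),\qquad T=R_{2\pi}.
\]
The map $T$ moves only the frames at diffractive vertices.

Suppose that a geodesic reaches $P$, and let $\beta$ be the {\it backward direction}, which points back along it. We continue the geodesic in the direction $\beta-\pi$, so that it is a limit of geodesics displaced to its left. This defines a flow $g_\ell$ on $Y$. The bijection
\[
g(\ell,\tau)=R_{-\tau}\,g_\ell\,R_\tau\qquad(\ell>0,\ \tau\in\R)
\]
carries a frame parallel to itself along the vector $\ell e^{i\tau}$, read in that frame. Let $\cG$ be the group generated by these maps and $T$. Its elements roll frames along polygonal paths, and passing a vertex on the other side amounts to inserting $T^{\pm1}$. In particular, on a finite set of frames, $g(\ell,\tau)^{-1}$ and $\iota g(\ell,\tau)\iota$ agree with products of $T^{\pm1}$ and maps $g(\ell',\tau')$. Bijections act on functions by $g\delta_y=\delta_{gy}$.

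A {\it leg} is a geodesic segment going from $0$ or a vertex to a vertex. A geodesic of length $R$ crosses $O(R+1)$ sides, so there are $e^{O(R+1)}$ legs of length at most $R$. The additive semigroup $\cL$ generated by their lengths is therefore discrete. Let $W$ be the space of finitely supported functions on the frames at diffractive vertices, and set
\[
M(\ell,\tau)=(1-T)\,g(\ell,\tau),\qquad \mu=\sum_{\theta}e^{i\theta}\delta_{(0,\theta)} .
\]
We call the operators $M(\ell,\tau)$ {\it letters}. As a map from $W\oplus\C\mu$ to $W$, a letter involves finitely many frames, and it vanishes unless $\ell\in\cL$. We have
\begin{equation}\label{rot}
M(\ell,\tau+t)=R_{-t}M(\ell,\tau)R_t,\qquad R_t\mu=e^{-it}\mu .
\end{equation}

\begin{lm}\label{straight}
Let $g\in\cG$ and let $F$ be a finite set of frames at vertices. On functions supported in $F$, the operator $(1-T)g$ agrees with a polynomial in the letters and $T^{\pm1}$.
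\end{lm}
\begin{proof}
We argue by induction on the length of the path. Inserting $T^{\pm1}$ at a point where the first segment meets a vertex changes $g$ by an operator $\pm g'M(\ell',\tau')T^j$, where $g'$ is shorter than $g$ by at least $\min\cL$. Such changes are covered by the induction. We may thus assume that the angles of the first two segments differ by at most $\pi$.

Slide their common endpoint along the second segment, keeping the first one straight. The path does not get longer, and its action on $F$ changes only by finitely many insertions of this kind. This removes one segment. When only one is left, $(1-T)g$ is a letter times a power of $T$.
\end{proof}

\subsection{The sum over chains}
For a vertex $P$, with $\al=\al_P$ and $a=a_P$, put
\begin{align*}
C_P(z)&=\frac1{4\al}\Big[\cot\frac{a(z-\pi)}2-\cot\frac{a(z+\pi)}2\Big],\\
E_P(z)&=-\frac1{2\al}\Big[\frac1{\sin a(z-\pi/2)}+\frac1{\sin a(z+\pi/2)}\Big].
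\end{align*}
At a diffractive vertex, $C_P$ has residue $\pm1/2\pi$ at $z\equiv\pm\pi \pmod{2\al}$; at other vertices it is zero. The function $E_P$ is odd, and
\begin{equation}\label{Eexp}
E_P(z)=-\frac{2i}\al\sum_{m=1,3,5,\dots}\cos\frac{ma\pi}2\;e^{-imaz}\qquad(\im z<0).
\end{equation}

A {\it chain} $\gamma$ consists of $n\ge0$ legs joining $0,P_1,\dots,P_n$ in succession. The $j$-th leg has length $\ell_j$, leaves in the direction $o_j$, and arrives with backward direction $\beta_j$. The chain ends in one of two ways.
\begin{itemize}
\item It stops at $P_n$, with $n\ge1$. Then we put $H=0$ and $E_\gamma=E_{P_n}$.
\item It leaves in a direction $o_{n+1}$ along a geodesic which, displaced infinitesimally to the left, crosses a side perpendicularly at distance $H>0$. Then $E_\gamma=-\chi\,C_{P_n}(\cdot-o_{n+1})$, with $\chi$ taken just before the crossing.
\end{itemize}
Its length is $L_\gamma=H+\sum\ell_j$, and its amplitude is
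\[
R_\gamma(s)=e^{i(o_1+is_1)}\prod_{j=1}^{n-1}C_{P_j}(\beta_j-o_{j+1}+is_j-is_{j+1})\;E_\gamma(\beta_n+is_n),\qquad s\in\R^n .
\]
For $n=0$ this means $-\chi e^{io_1}$. Poles are avoided by adding to $is_j$ infinitesimals $\varepsilon_1<\dots<\varepsilon_n<0$.

Let $F_\gamma$ be the push-forward of $R_\gamma\,ds$ by $h=H+\sum\ell_j\cosh s_j$. It is a distribution supported in $[L_\gamma,\infty)$. For $t>L_\gamma$ the sphere $\{h=t\}$ is transversal to all intersections of polar hyperplanes. It can therefore be pushed off them, to the prescribed side, inside the complex fibre. Calling the resulting cycle $c_t$, we have
\begin{equation}\label{minor}
F_\gamma(t)=\int_{c_t}R_\gamma\,\frac{ds}{dh},
\end{equation}
and $F_\gamma$ is analytic on $(L_\gamma,\infty)$.

\begin{teo}\label{cancel}
If the hot spot is stationary, then $\sum_{L_\gamma=L}F_\gamma=0$ for every $L$.
\end{teo}
\begin{proof}
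The odd extension to $S$ of $U=k^2\int_0^\infty e^{-k^2t}u\,dt$ solves $(k^2-\De)U=k^2\chi$. We construct it for large $k$.

For a frame $y$, define distributions $B^\pm(y)$ in the variable $s\in\R$ as follows. Follow the geodesic from $y$, displaced infinitesimally to the left for $B^+$ and to the right for $B^-$. Add $e^{-k\ell\cosh s}A_P(\beta\mp0+is)$ for each vertex $P$ passed at distance $\ell>0$ with backward direction $\beta$. Add $-\chi e^{-kH}\delta(s)$ for each perpendicular crossing of a side at distance $H>0$. Here
\begin{equation}\label{Aeq}
A_P(z)=E_P(z)+\sum_o\int_\R C_P(z-o-is)\,B^+(P,o)(s)\,ds .
\end{equation}
The Fourier transforms of $C_P(\theta\pm0+i\,\cdot)$ and $E_P(\theta\pm0+i\,\cdot)$ are bounded uniformly in $\theta$. Multiplication by $e^{-k\ell\cosh s}$ has norm $O(e^{-k\ell/2})$ on $H^{-1}(\R)$. Hence, for large $k$, iteration solves \eqref{Aeq} by a series converging absolutely in $H^{-1}$ on vertical lines, uniformly in the line. Set
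\[
\tilde U(x)=\chi(x)+\sum_\theta\int_\R B^+(x,\theta)(s)\,ds .
\]

Each term of the sum is a superposition of plane waves solving $\De v=k^2v$, cut off along some geodesics. Across a side, $\chi-\chi e^{-kH}$ is $C^1$. Consider the terms that are discontinuous along the oriented geodesic through $y=(x,\theta)$. On its two sides their total value is $\int B^\pm(y)\,ds$, and their total gradient is $k\int e^{i(\theta+is)}B^\pm(y)\,ds$. So we must show that $B^+=B^-$.

Let $P$ be the first vertex on the geodesic, at distance $\ell$. By \eqref{Aeq}, the jump $A_P(\beta+0+is)-A_P(\beta-0+is)$ equals $B^+(P,\beta-\pi)-B^+(P,\beta+\pi)$ plus the jump of $E_P$. The latter is $-\delta$ at $\beta=\pm\pi/2$ and $\delta$ at $\beta=\al_P\pm\pi/2$, and it compensates exactly the perpendicular crossings at $P$. Thus
\[
(B^+-B^-)(y)=e^{-k\ell\cosh s}\,(B^+-B^-)(P,\beta+\pi),
\]
and iteration gives $B^+=B^-$. So $\tilde U$ solves the equation away from the vertices. At distance $r$ from a vertex it is $O(|\log r|^{1/2})$, and hence $\tilde U=U$ by the maximum principle.

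It follows that $\nabla U(0)=k\sum_\gamma\int e^{-kt}F_\gamma(t)\,dt$. The chains longer than $R$ contribute $O(e^{-kR/3})$. If $\nabla U(0)=0$, the locally finite sum $\sum F_\gamma$ therefore vanishes. Since $F_\gamma$ is analytic beyond $L_\gamma$, the claim follows by induction on $L$.
\end{proof}

The shortest chains give a condition found in \cite{MS1}.

\begin{coro}\label{first}
If the hot spot is stationary, the points of $\pa\Om$ nearest to $0$ have sum zero. In particular, a triangle must be equilateral.
\end{coro}

\section{The symmetry of the conductor}\label{sec:sym}

Our main result is the following.

\begin{teo}\label{main}
The hot spot of a convex polygon $\Om$ is at $0$ for all $t>0$ if and only if $\Om$ is invariant under a nontrivial rotation about $0$.
\end{teo}

Sufficiency follows from the uniqueness of the hot spot. {\it From now on we assume that the hot spot is stationary.} Necessity is the combination of Propositions \ref{lattice}, \ref{hidden}, \ref{rational} and \ref{irrational}.

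\subsection{Lattice polygons}
We call $\Om$ a {\it lattice polygon} if its angles are all multiples of $\pi/4$ or all multiples of $\pi/6$. No condition is imposed on the lengths of the sides.

\begin{lm}\label{obtuse}
In a lattice polygon, consider a set of obtuse vertices at distance $r$ from $0$. Suppose that the $F_\gamma$ of the segments joining $0$ to them add up to zero on $(r,\infty)$. Then those vertices of the set with a given angle and a given backward direction $\beta$ have sum zero.
\end{lm}
\begin{proof}
By \eqref{minor}, $\sum_P P\,[e^{-s}E_P(\beta_P+is)+e^{s}E_P(\beta_P-is)]=0$. Expand by \eqref{Eexp} as $s\to+\infty$. Either $a_P=4/3$ for all $P$, or $a_P\in\{3/2,6/5\}$ for all $P$. In both cases the decay rates $ma\pm1$, with $m$ odd, are all distinct, and $\cos(ma\pi/2)\ne0$. Hence $\sum_{a_P=a}Pe^{-ima\beta_P}=0$ for all odd $m>0$. Distinct $\beta\in(0,\pi/a)$ give distinct numbers $e^{2ia\beta}$, and the claim follows.
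\end{proof}

\begin{prop}\label{lattice}
A lattice polygon is invariant under a rotation of order $2$ or $3$ about $0$.
\end{prop}
\begin{proof}
Let $\rho$ be a rotation of order $2$ or $3$ with $\rho\Om\ne\Om$. Let $B_r$ be the largest open disc about $0$ in which the two polygons agree. For $z\in\pa\Om\cap\pa B_r$, let $\mathcal E(z)$ be the set of unit complex numbers $\kappa$ such that $\kappa^{-1}\Om=\Om$ near $z$. Call a set {\it balanced} if its sum is zero.

Apply Theorem \ref{cancel} with $L=r$. Chains other than radial segments stay in $B_r$; they are permuted by $\rho$ and cancel. A non-obtuse vertex on $\pa B_r$ has both sides entering $B_r$, so these vertices are permuted by $\rho$ and cancel too. By Lemma \ref{obtuse}, $\mathcal E(z)$ is balanced for every obtuse vertex $z\in\pa B_r$.

If $\rho\in\mathcal E(z)$ for all of them, their chains cancel as well. What remains says that the points where $\pa B_r$ touches an open side are balanced, and by the maximality of $r$ one of these has $\rho\notin\mathcal E(z)$. In either case we find $z$ such that
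\[
\mathcal E(z)\text{ is balanced},\qquad 1\in\mathcal E(z),\qquad\rho\notin\mathcal E(z).
\]

If the angles are multiples of $\pi/4$, then $\mathcal E(z)$ consists of eighth roots of unity. A balanced set of these is invariant under $-1$. Hence $\Om=-\Om$.

Now let the angles be multiples of $\pi/6$, and suppose that neither symmetry holds. Let $Z_6$ be the group of sixth roots of unity. In a balanced set of twelfth roots, the part lying in $Z_6$ is balanced. So $\mathcal E(z)\cap Z_6$ is an equilateral triangle when $\rho=-1$, and consists of one or two antipodal pairs when $\rho$ has order $3$.

The tangent cones at $z$ of the six polygons $\kappa^{-1}\Om$, $\kappa\in Z_6$, agree on the half-plane facing $0$, so they are nested. The $\kappa$ giving the smallest cone form a balanced set, which equals $\mathcal E(z)\cap Z_6$ or is disjoint from it. It is therefore of the same kind.

Put $\Om_*=\bigcap_{\kappa\in Z_6}\kappa\Om$. The {\it type} of a side of $\Om_*$ is the set of $\kappa\in Z_6$ for which this side lies on $\pa(\kappa^{-1}\Om)$. We have found a side whose type is a triangle, and a side whose type consists of one or two pairs. Hence $\Om_*$ is a dodecagon, the intersection of two regular hexagons, and the two kinds alternate. Its vertices lie on a circle.

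Let $v$ be a vertex of $\Om$. Its normal cone contains two adjacent normals $\nu_1,\nu_2$ of $\Om_*$. The vertex $c$ of $\Om_*$ between them is a positive combination of $\nu_1,\nu_2$, and $v\cdot\nu_i\ge c\cdot\nu_i$. Thus $|v|\ge|c|$, with equality only if $v=c$ and the angle at $v$ is $5\pi/6$. For $\kappa\in Z_6$, the point $\kappa c$ is a vertex of $\Om$ exactly when $\kappa$ belongs to the types of both sides at $c$. This selects one or two points of a triangle, which are not balanced. But these are nearest vertices of $\Om$, so Theorem \ref{cancel} with $L=|c|$ and Lemma \ref{obtuse} say that they are balanced. This is a contradiction.
\end{proof}

\subsection{Hidden symmetries}
A {\it linking} is an equivalence relation $\sim$ on $Y$, with classes of bounded size, that is preserved by $\cG$, by all $R_t$ and by $\iota$.

\begin{prop}\label{hidden}
Suppose that $\Om$ is not a lattice polygon, and that two distinct frames at $0$ are equivalent under some linking. Then $\Om$ is invariant under a nontrivial rotation about $0$.
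\end{prop}
\begin{proof}
Call a germ of isometry $\phi$ between regular points of $S$ a {\it local symmetry} if $\phi y\sim y$ when it preserves orientation, and $\phi y\sim\iota y$ when it does not. If this holds for one frame, it holds for all nearby frames. Local symmetries can be composed and continued along paths, and there are boundedly many at each point.

The fixed lines of local reflections, which we call {\it mirrors}, are geodesics that can end only at vertices. They include the sides. They cannot accumulate at a regular point, because the reflections in two very close lines generate many germs. So they cut $\Om$ into finitely many convex {\it chambers}. Local symmetries map chambers onto chambers; in particular, adjacent chambers are mirror images. At both ends of a side of a chamber which is interior to $\Om$, the angle of the chamber is at most $\pi/2$.

By assumption, the local symmetries fixing $0$ include a rotation of some maximal order $m\ge2$. The union $K$ of the closed chambers containing $0$ is invariant under it. We may assume that $K\ne\overline\Om$. Then some chamber containing $0$ has an interior side $AB$ that does not contain $0$.

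If $0$ were inside this chamber, the rotated copies of $AB$ would force it to be a rectangle or an equilateral triangle, and $\Om$ would be a lattice polygon. So $0$ lies on a mirror, and is a vertex of the chamber with angle $\pi/m$. The chamber is not a rectangle, so it has at most three non-obtuse angles. It is therefore the triangle $0AB$.

An angle at $A$ or $B$ which is not of the form $\pi/n$ sits at a vertex of $\Om$, where at least three chambers meet; so it is less than $\pi/3$. There is such an angle, since $\Om$ is not a lattice polygon. After relabelling, only two cases remain.

{\it Case $m=5$, with angles $3\pi/10$ at $A$ and $\pi/2$ at $B$.} Then $K$ is a regular pentagon. At most three chambers meet at $A$, so some but not all sides of $K$ lie on $\pa\Om$. This contradicts Corollary \ref{first}.

{\it Case $m=2$, with angles in $(\pi/4,\pi/3)$ at $A$ and in $(\pi/6,\pi/4)$ at $B$.} Then $K$ is a rhombus. At most three chambers meet at any copy of $A$. By Corollary \ref{first}, the interior sides of $K$ are $AB$ and its opposite. So $B\in\pa\Om$, and at most five chambers meet at $B$.

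The first chamber beyond $AB$ is the third one at $A$. From it one can only turn around $B$, into a second and a third chamber. A fourth can be attached to the side of the third opposite to $B$, and its remaining sides are then on $\pa\Om$. Thus the part of $\Om$ beyond $AB$ is an initial part of a fixed string of four chambers. The same holds for the opposite side.

Suppose that $\Om\ne-\Om$. Then $\Om$ is obtained from $\Om_0=\Om\cap(-\Om)$ by attaching a region along a single segment $J$. Let $v=\int_0^\infty u\,dt$. The function $w(x)=v(x)-v(-x)$ is harmonic in $\Om_0$. It is positive on $J$, negative on $-J$, and zero on the rest of $\pa\Om_0$. By the maximum principle, $\{w>0\}$ and $\{w<0\}$ are connected. Since $w(0)=0$ and $\nabla w(0)=0$, these sets alternate at least four times around $0$. This is impossible in the plane (compare \cite{AM}).
\end{proof}

\section{Separating chains of equal length}\label{sec:sep}

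\subsection{Words and alien derivations}
A {\it word} is a sequence $w=((\ell_1,\tau_1),\dots,(\ell_n,\tau_n))$ with $\ell_j>0$ and $\tau_j\in\R$. Its legs are the vectors $Z_j=\ell_je^{i\tau_j}$. Put $h_w=\sum\ell_j\cos(z_j-\tau_j)$, $z_{n+1}=0$, and
\[
\la_w[N]=\int e^{-kh_w}\,\frac{N(z)\,dz_1\cdots dz_n}{\prod_{j=1}^n(e^{iz_j}-e^{iz_{j+1}})},\qquad z_j=\tau_j+\varepsilon_j+is_j,\quad s\in\R^n .
\]
The {\it minor} of $\la_w[N]$ is the function \eqref{minor} formed with this integrand. It is the Borel transform of the asymptotic expansion as $k\to\infty$.

The {\it words of a chain} $\gamma$ are those, with the same lengths, for which $R_\gamma$ has a pole along every hyperplane $z_j=z_{j+1}$. Decompose each factor of $R_\gamma$ into partial fractions. On any strip $|\im s_j|<D$, this writes $R_\gamma$ as a finite sum of integrands of the above form, where $w$ is a word of $\gamma$ and $N$ is holomorphic in the strip.

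An {\it interval} is a set $I$ of consecutive indices in $\{1,\dots,n+1\}$. It is {\it terminal} if it contains $n+1$. Let $Z_I$ and $\ell_I$ be the sums of $Z_j$ and $\ell_j$ over $I$, with $Z_{n+1}=\ell_{n+1}=0$. The {\it exponents} of $I$ are $\pm|Z_I|$, or $\re Z_I$ if $I$ is terminal. Its {\it weights} are its exponents minus $\ell_I$. The exponents of $w$ are the sums of exponents over partitions into intervals.

The word $w/I$ is obtained by {\it merging} the legs of $I$ into the single leg $Z_I$. If $I$ is terminal, we delete them instead and multiply the integral by $e^{-k\re Z_I}$. We write $\operatorname{Res}_I$ for the residue along the hyperplanes $z_j=z_{j+1}$ with $j,j+1\in I$.

Fix $\nu\in\C^n$. Let $\cH_w$ be the top algebraic de Rham cohomology, twisted by $e^{i\nu\cdot z-kh_w}$, of the complement of the polar divisors in the torus with coordinates $e^{iz_j}$. It is a differential module over $\C(k)$. Keeping only a subset $J$ of the divisors gives a module $\cH^J_w$. This is a tensor product over the intervals that $J$ connects.

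The residue identifies the quotient of $\cH_w^J$ by all $\cH_w^{J'}$, $J'\subsetneq J$, with the top cohomology of the intersection of the divisors in $J$. In that quotient a non-terminal interval contributes Bessel's equation, with exponents $\pm|Z_I|$, or a module of rank at most one if $Z_I=0$. A terminal interval contributes $e^{-k\re Z_I}$. Hence $\cH_w$ has finite rank, and its formal solutions at infinity involve only the exponentials $e^{-ck}$, with $c$ an exponent of $w$. The asymptotic expansion of $\la_w$ is one such solution, which we also denote by $\la_w$.

We use the following standard facts on equations of this kind \cite{PS,LR,Sa}. Split the logarithms of the Stokes automorphisms at $\arg k=0$ and $\arg k=\pi$ according to the shift $\om\in\R\setminus\{0\}$ of the exponent. The components are the {\it alien derivations} $\De_\om$. They are $\C(k)$-linear derivations of the ring generated by the formal solutions. They send a solution with exponent $c$ to a solution with exponent $c+\om$. Moreover, the minor of $\De_\om\la$ is a universal linear combination of branches of the minor of $\la$. These branches are reached by following the real axis from $c$ to $c+\om$, passing on either side of the points of any finite set that contains the exponents.

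By a {\it derivation of weight $\om$} we mean a Lie polynomial in the $\De$'s that shifts exponents by $\om$.

\begin{lm}\label{subst}
Let $\pa$ be a derivation of weight $\om$. Suppose that $\om\ne-|Z_I|-\ell_I$ for all non-terminal intervals of $w$. Then
\[
\pa\la_w=\sum_I\kappa_I\;\la_{w/I}\circ\operatorname{Res}_I ,
\]
where $I$ runs over the intervals having weight $\om$. The constant $\kappa_I$ depends only on $\pa$, on the legs and the $\nu_j$ of $I$, and on whether $I$ is terminal.
\end{lm}
\begin{proof}
We use induction on the number of divisors, allowing the last one to be absent. On $\cH_w^J$, with $J$ a proper subset, $\la_w$ is a product, and the formula holds by the Leibniz rule. Subtract from $\pa\la_w$ the terms of all proper intervals. The difference vanishes on these $\cH_w^J$, so it factors through the total residue. It is thus a solution of the equation of the merged word with a prescribed exponent. Such a solution is a multiple of $\la_{w/I}$ if the whole interval $I$ has weight $\om$, and is zero otherwise.
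\end{proof}

For an irrational angle the poles of $R_\gamma$ are dense modulo $2\pi$. We therefore need a bound that does not depend on the word.

\begin{lm}\label{strip}
For all $n$ and $p$ there is $D$ with the following property. Let $w$ have at most $n$ legs, and let $N$ be holomorphic for $|\im s_j|<D$. Then the minor of $\la_w[N]$ continues along all the paths that define a product of $p$ alien derivations, and the continuation depends continuously on $N$.
\end{lm}
\begin{proof}
Consider a point where $h_w$ is at distance at least $\delta$ from the exponents. The divisors through it partition the indices into intervals. The part $h_I$ of $h_w$ belonging to a non-terminal interval satisfies $h_I^2+h_I'^2=|Z_I|^2$, where the derivative refers to a common translation of its variables. So $|h_I'|\ge\delta/n$ for some $I$. A partition of unity gives a bounded vector field, tangent to the divisors, that lifts $d/dt$. Hence $h_w$, restricted to the complement of the divisors, is a fibration away from the exponents. For entire $N$ the minor is continued by transporting $c_t$.

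Let a segment $[t_0,t_1]$ avoid the exponents. In the torus, its preimage retracts by deformation onto the fibre over $t_1$. These pairs form a semialgebraic family, with parameters $Z_1,\dots,Z_n,t_0,t_1$. By Hardt's theorem \cite[Theorem 9.3.2]{BCR}, it is semialgebraically trivial over finitely many pieces. On each piece the deformation can be chosen semialgebraic \cite[Chapter III]{DK}. Its tracks then form a semialgebraic family of arcs, so the argument of each $e^{iz_j}$ varies along them by at most a constant depending on $n$.

In the complement of the exponents of $w$, any initial part of one of our paths is homotopic to a polygonal line whose number of sides is bounded in terms of $n$ and $p$. So the transported cycle always has a representative in a strip of fixed width. Approximating $N$ by entire functions concludes the proof.
\end{proof}

The functions $e^{i\nu\cdot z}$ span a dense subspace. Therefore an identity between minors that holds for all $\nu$, and whose two sides are continuous in $N$, holds for every $N$ holomorphic in a wide enough strip.

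\subsection{Two merging operations}
Let $\cF$ be the free algebra on symbols $x(\ell,\tau)$, with $\ell\in\cL$ and $\tau\in\R$. We identify $w$ with $x(\ell_n,\tau_n)\cdots x(\ell_1,\tau_1)$, and we let $x(\ell,\tau)$ act as $M(\ell,\tau)$. Make $\cF$ a Hopf algebra by declaring each series $G_\tau=1+\sum_\ell x(\ell,\tau)$ group-like. The components $\xi(\ell,\tau)$ of $\log G_\tau$, graded by length, are primitive and generate $\cF$.

The adjoint action $\Ad$ is the action of $\cF$ determined by $\Ad(\xi)=[\xi,\cdot\,]$ for primitive $\xi$. Let $p\mapsto\bar p$ be the automorphism $\xi(\ell,\tau)\mapsto-\xi(\ell,-\tau)$.

Suppose that the constants $\kappa_I$ of a merging are trigonometric polynomials in $2\pi\nu$. Each monomial translates the $\tau_j$ by multiples of $2\pi$, that is, it selects another diagonal of the same integrand. After fixing the angle of the merged leg in $\R$, we can thus {\it record} the merging by a sum $\sum m(w)\,w$. This means that a polar part $N\prod_j(2\pi i(z_j-z_{j+1}))^{-1}$ along the diagonal of $w$ is replaced by $m(w)N(z,\dots,z)$. The coefficients are invariant under a common translation of all the angles.

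\begin{lm}\label{long}
The derivation $K=[\De_{2b},\De_{-2b}]$ merges only intervals with $\ell_I\ge b$ whose legs all have the same direction. The merging into a leg $(b,\tau)$ is recorded, up to a nonzero factor, by
\begin{equation}\label{X}
X(b,\tau)=x(b,\tau-2\pi)+2x(b,\tau)+x(b,\tau+2\pi)+\cdots .
\end{equation}
The dots stand for words with at least two legs, with total length $b$ and angles in $\{\tau,\tau\pm2\pi\}$.
\end{lm}
\begin{proof}
Intervals of weight zero are straight. If $\ell_I<b$, no two exponents of the corresponding word differ by $2b$, so $\kappa_I=0$.

In a straight word all variables have the same phase $\cos(z-\tau)$, up to positive factors. For $0<\arg k<\pi$ let $\Gamma_m$ be its steepest descent contour through $\tau+m\pi$. Consider products of copies of these contours, slightly displaced so as to be disjoint modulo $2\pi$. They avoid the poles, and the integrals over them are the Borel sums of their expansions.

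Across $\arg k=\pi$, each $\Gamma_m$ with $m$ even acquires $\pm\Gamma_{m-1}\pm\Gamma_{m+1}$, and the others do not change. Across $\arg k=0$ the parities are exchanged. So $K\la_w=\De_{2b}\De_{-2b}\la_w$ is a combination of integrals over products of $\Gamma_0,\Gamma_{\pm2}$, with coefficients independent of $\nu$. Restoring the standard order of the displacements produces residues, and gives the stated range of angles. For a single leg we obtain a nonzero multiple of $\Gamma_{-2}+2\Gamma_0+\Gamma_2$.
\end{proof}

\begin{lm}\label{step}
Let $x_0$ stand for a leg $(r,\vartheta)$, and let $\ell\in\cL$ with $r>3\ell$. Suppose that
\[
\om=|re^{i\vartheta}+\ell e^{i\tau}|-r-\ell\notin-2\cL\cup\{0\}.
\]
Consider the words made of $x_0$ and of legs of total length $\ell$ with angles in $\tau+2\pi\Z$. Let $\vartheta'$ be the argument of their sum that is nearest to $\vartheta$.

There is a derivation of weight $\om$ whose merging of these words into the angle $\vartheta'+2\pi q$ is recorded by $\Ad(p_q)x_0$, for finitely many $q\in\Z$. Modulo words with at least two legs, $p_0=x(\ell,\tau)$ and $p_q=0$ for $q\ne0$. When all angles change sign, the merging is recorded by $\Ad(\bar p_q)x_0$.
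\end{lm}
\begin{proof}
Take first the word with two legs that begins with $x_0$. Put $\varsigma=s_2-s_1$ and $\varrho e^{\pm\psi}=r+\ell e^{\pm\varsigma}$. The phase is $\varrho\cosh(s_1+\psi)$. After integrating in $s_1$, the minor becomes
\[
\int\frac{G(\varsigma,t)}{\sqrt{t-\varrho(\varsigma)}}\,d\varsigma ,
\]
taken between the two roots of $\varrho=t$ near $\varsigma=0$. For $t$ near $[r-\ell,r+\ell]$ and $\varsigma$ near the imaginary axis, $G$ is holomorphic except for a $2\pi i$-periodic row of simple poles.

The critical points of $\varrho$ are the points $i\pi j$, with values $r\pm\ell$. As $t$ goes from one value to the other, the ends of a segment centred at $i\pi j$ travel to $i\pi(j\pm1)$. So $\De_{\mp2\ell}$ replaces this segment by those centred at $i\pi(j\pm1)$. The alien derivation leading to the exponent $r+\ell+\om$ replaces it by the residue at the pole within distance $\pi$ of $i\pi j$. All the coefficients are nonzero and independent of $\nu$.

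Form the iterated commutator of $m$ alternating terms $\De_{-2\ell},\De_{2\ell},\dots$ and of this last derivation. It acts as a nonzero multiple of their composition, because the other orders pass through numbers that are not exponents. It yields the residues at the $m+1$ poles with $|\varsigma|<(m+1)\pi$, and the outermost one has a nonzero coefficient. A linear combination $\pa$ of these commutators therefore selects any prescribed pole. The merged contour stays near $\vartheta$.

In the longer words no proper interval has weight $\om$. So $\pa\la_w$ is a constant $\kappa(\nu)$ times the merged integral. This constant is $\Z^n$-periodic in $\nu$. By Lemma \ref{strip} it is entire of exponential type. Hence it is a trigonometric polynomial.

To find the form of the record, give each leg $(\ell',\tau')$ the density $e^{-k\ell'\cos(z-\tau')+i\nu\ell'z}$, now with $\nu\in\C$. Put
\[
\Psi(z)=1+\sum_w w\int\prod_{j=1}^n\frac{(\text{density})_j\,dz_j}{2\pi i\,(z_j-z_{j+1})},\qquad z_{n+1}=z,
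\]
using finitely many angles, and working modulo words that contain $x_0$ twice. Then $\Psi\to1$ at infinity. Across $\re z=\tau'$ it is multiplied by $G_{\tau'}$, with the densities inserted, and this factor is group-like. We regard $x_0$ as primitive.

By Liouville's theorem the solution of this Riemann--Hilbert problem is unique, so $\Psi$ is group-like. Its coefficient of $1/z$ at infinity is therefore primitive. Applying $\pa$ and varying $\nu$, we see that the record is primitive for each $q$. A primitive element linear in $x_0$ has the form $\Ad(p_q)x_0$, where $p_qx_0$ is its part with first leg $x_0$.

Finally, $\Psi(-z)$ solves the same problem with $\nu$ replaced by $-\nu$, and with the factor $G_{\tau'}^{-1}$ on $\re z=-\tau'$. This gives the last assertion.
\end{proof}

\subsection{The main identity}
The residues of $C_P$ are the entries of the letters. Fix a word $w$ and use the coordinates $z_j=\tau_j+is_j$. Add the polar parts along $z_1=\dots=z_n=z$ of all the chains with these lengths that end at a vertex. With the normalization above, the result is
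\begin{equation}\label{Phi}
\Phi_w(z)=e^{iz}\sum_{(P,\theta)}\big[g(\ell_n,\tau_n)M(\ell_{n-1},\tau_{n-1})\cdots M(\ell_1,\tau_1)\mu\big](P,\theta)\;E_P(\theta+\pi+z),
\end{equation}
where $P$ runs over the vertices. We extend $\Phi_w$ linearly to $\cF$.

Let $f\in\R\setminus\Z$. Expand $\Phi_w$ for $\im z<0$ if $f>0$, and for $\im z>0$ if $f<0$. By \eqref{Eexp}, the coefficient of $e^{i(1-f)z}$ is $\si_f\,w\mu$, where $\si_f$ is a linear form on $W$ with
\[
\si_f\,\delta_{(P,\theta)}=c_P(f)\,e^{-if\theta},\qquad c_P(f)\ne0\iff f\text{ is an odd multiple of }a_P .
\]
Here we have used $\si_fR_t=e^{-ift}\si_f$ to supply the missing factor $1-T$.

Now fix a word $p=((\ell_1,\tau_1),\dots,(\ell_n,\tau_n))$ in $\cF$ and a leg $(b,\tau_0)$. Put
\[
C_j=\ell_1+\dots+\ell_j,\quad Y_j=be^{i\tau_0}+Z_1+\dots+Z_j,\quad \om_j=|Y_j|-|Y_{j-1}|-\ell_j .
\]
Write $C=C_n$ and assume $b>4C$. A {\it competitor} is obtained from a word of a chain of length $b+C$ by merging a straight non-terminal interval of length at least $b$. We call the merged leg its {\it long leg}, and denote it by $I_0$. We say that $p$ is in {\it general position} if the following conditions hold.
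\begin{enumerate}
\item[(G1)] No $\om_j$ lies in $-2\cL\cup\{0\}$. No $\om_j$ equals $\pm|Z_I|-\ell_I$ or $\re Z_I-\ell_I$ for an interval with $\ell_I\le C$ in a word of a chain of length $b+C$.
\item[(G2)] Suppose that $I_0\subset I_1\subset\dots\subset I_n$ are intervals of a competitor, and that $|Y_j|-b-C_j$ is a weight of $I_j$ for each $j$. Then $I_n$ is not terminal, and some orthogonal map $O$ takes the long leg to $Y_0$, and the legs of $I_j\setminus I_{j-1}$ to positive multiples of $Z_j$ with sum $Z_j$.
\item[(G3)] Any two such maps satisfy $O(1)\,O'(1)\ne Y_n/\overline{Y_n}$.
\end{enumerate}
These conditions involve the angles only modulo $2\pi$. A {\it refinement} of $p$ is obtained by cutting its legs into pieces with lengths in $\cL$ and changing angles by multiples of $2\pi$. Modulo $2\pi$ there are finitely many refinements.

\begin{teo}\label{identity}
Suppose that all refinements of $p$ are in general position. Put $X=X(b,\tau_0)$ and $X'=X(b,-\tau_0)$. Then, for every non-integer $f>1$,
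\begin{equation}\label{id}
\si_f\,(\Ad(p)X)\,\mu+\si_{2-f}\,(\Ad(\bar p)X')\,\mu=0 .
\end{equation}
If all sides of $\Om$ have directions in $(\pi/N_0)\Z$, the same holds for the part $\mu_0$ of $\mu$ with $\theta\in(\pi/N_0)\Z$.
\end{teo}
\begin{proof}
Let $\pa_j$ be given by Lemma \ref{step} for the legs $Y_{j-1}$ and $(\ell_j,\tau_j)$, with $\arg Y_{j-1}$ taken near $\tau_0$. By Lemma \ref{strip}, we may apply the continuations that define $\pa_n\cdots\pa_1K$ to the identity of Theorem \ref{cancel} with $L=b+C$, and compute word by word.

The derivation $K$ produces competitors, and words with no long leg. By (G1), $\pa_j$ kills the latter, and in a competitor it merges only intervals containing the long leg. For these intervals $-|Z_I|-\ell_I\le-b<\om_j$, so Lemma \ref{subst} applies at each step. The result is a sum over nested intervals as in (G2). They use up the whole length $b+C$. So the chain ends at a vertex, and a single leg of length $|Y_n|$ remains.

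Translate the angles so that the long leg has angle $\tau_0$ or $-\tau_0$, according as $O$ preserves orientation or not. Let $\vartheta=\arg Y_n$. By Lemmas \ref{long} and \ref{step}, the minor of $\int e^{-k|Y_n|\cosh s}\Phi(\vartheta+is)\,ds$ vanishes, where
\[
\Phi(z)=\sum_q\big[\Phi_{\Ad(p_q)X}(z+2\pi q)+\Phi_{\Ad(\bar p_q)X'}(-z-2\pi q)\big].
\]
Here $p_0=p$ and $p_q=0$ for $q\ne0$, modulo refinements of $p$ with more legs. The vanishing of the minor means that $\Phi(z)=-\Phi(2\vartheta-z)$.

Each pole of $\Phi$ satisfies $e^{iz}=O(1)$ for one of the maps $O$. By (G3), the two sides of this equation have no common pole, so $\Phi$ is entire. Since $a_P>1$, it tends to zero uniformly as $|\im z|\to\infty$. It is also uniformly bounded on the vertical lines that keep a fixed distance from the poles of its summands. Hence $\Phi=0$.

Let $\mathcal I(p)$ be the left side of \eqref{id}. The coefficient of $e^{i(1-f)z}$ in the lower half-plane gives $\sum_qe^{-2\pi ifq}\mathcal I(p_q)=0$. Descending induction on the number of legs of the refinements yields $\mathcal I(p)=0$.

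Under the last hypothesis, the summands coming from $\mu_0$ have their poles in $\pi/2+(\pi/N_0)\Z$, and the other summands have none there. So the former add up to an entire function by themselves, and the same argument applies.
\end{proof}

\section{Rational polygons}\label{sec:rat}

In this section all vertices are rational and $\Om$ is not a lattice polygon. Make one side horizontal, and let $N_0$ be the least integer such that all angles lie in $(\pi/N_0)\Z$. Then $N_0\notin\{1,2,3,4,6\}$. The frames whose angle with the sides lies in $(\pi/N_0)\Z$ form a $\cG$-invariant set $Y^0$. Away from the vertices, its components are copies of the translation surface $\Sigma$ that unfolds $\Om$. The group of periods of $\Sigma$ is invariant under a rotation of order $N_0$, so it is not discrete. In particular, $\Sigma$ is not a translation cover of a torus.

Such a surface has a unique minimal translation quotient $\Sigma_{\min}$, and every translation quotient of $\Sigma$ covers $\Sigma_{\min}$ compatibly (\cite[Theorem 2.6]{Mo}, \cite[Section 3]{AW}). By uniqueness, the isometries of $\Sigma$ descend to $\Sigma_{\min}$. So $S$ is a branched cover of the quotient of $\Sigma_{\min}$ by its finite group of orientation-preserving isometries. Declare two frames {\it linked} if they have the same image there. This is a linking.

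\begin{lm}\label{sector}
{\rm(i)} Let $Q$ be an orthogonal projection of $\ell^2(Y^0)$ commuting with $\cG$. Then $Q\delta_y$ is supported on the frames linked to $y$.

{\rm(ii)} Let $v\neq0$ be finitely supported on $Y^0$. Then every open interval contains an angle $\tau$ such that $M(\ell,\tau)v\ne0$ for some $\ell$.
\end{lm}
\begin{proof}
(i) The number $\langle Q\delta_y,\delta_{y'}\rangle$ is constant on the $\cG$-orbit of $(y,y')$. If it is not zero, both projections of the orbit have fibres of bounded size, because $\|Q\|\le1$. The regular pairs in the orbit then complete to a compact translation surface that covers both copies of $\Sigma$. All three surfaces have the same minimal quotient, so $y\sim y'$.

(ii) Otherwise $g(\ell,\tau)v$ is $T$-invariant for every $z=\ell e^{i\tau}$ in a sector. Rolling $v$ inside the sector then does not depend on the path. Let $F(z)\subset\Sigma$ be the set of points that carry the result; its size is bounded.

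Take $z$ far from the boundary of the sector and a regular point $x\in F(z)$. Rolling along a loop at $x$ with period $h$ gives $x\in F(z+h)$. If $h$ is small, this yields $x-h\in F(z)$. There are arbitrarily many small periods, so $F(z)$ is arbitrarily large, a contradiction.
\end{proof}

\begin{lm}\label{genrat}
Let $p$ have two non-parallel legs. For all but countably many $\theta$, the word $p$ is in general position whenever $b$ is large and $\tau_0$ is close to $\theta$.
\end{lm}
\begin{proof}
In the words of chains, the legs of length at most $C$ belong to a finite set of vectors. Let $\mathbb K$ be a countable real field containing $\cL$, the coordinates of these vectors, and those of the legs of $p$. Assume that $e=e^{i\theta}$ is transcendental over $\mathbb K$. Let $b\to\infty$ and $\tau_0\to\theta$.

Then $\om_j\to Z_j\cdot e-\ell_j$, which is transcendental. This gives (G1).

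Suppose that intervals as in (G2) exist along a sequence. Let $S_j'$ and $C_j'$ be the sum and the total length of the legs of $I_j\setminus I_0$. We may assume that they are constant, and that the direction of the long leg tends to a unit vector $e'$. Put $S_j=Y_j-Y_0$. If $I_j$ is not terminal, then in the limit
\begin{equation}\label{limit}
S_j'\cdot e'-C_j'=S_j\cdot e-C_j .
\end{equation}
The interval $I_1$ is not terminal, by (G1) applied to $\om_2$. If a later interval were terminal, its weight could stay bounded only if $e'=1$. Then \eqref{limit} with $j=1$ would make $e$ algebraic. So \eqref{limit} holds for all $j$.

Two of the $S_j$ are independent, so $e$ is the image of $e'$ under an affine map $O$ defined over $\mathbb K$. Since $e'$ is then transcendental, $O$ maps the whole unit circle into itself. It is not constant, so it is orthogonal. Now \eqref{limit} gives $OS_j'=S_j$ and $C_j'=C_j$. By the equality case of the triangle inequality, the added legs are straight.

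The long leg has length exactly $b$, because the total length is at most $b+C$. Its image $Y_0'$ under $O$ satisfies $|Y_0'+S_j|=|Y_0+S_j|$ for all $j\ge0$. So $Y_0'=Y_0$, and (G2) holds.

Finally, $O(1)$ ranges over a finite set of algebraic numbers, while $Y_n/\overline{Y_n}\to e^2$. This gives (G3).
\end{proof}

Let $V$ be the image of $1-T$ in $\ell^2(Y^0)$. It is finite-dimensional, and $T$ fixes no nonzero vector in it. Let $\cA$ be the algebra generated by the letters on $V$. Let $V_\mu\subset V$ be the span of the vectors $w\mu_0$, with $w$ a nonempty word. The next lemma turns the commutators in \eqref{id} into products.

\begin{lm}\label{pure}
The algebra $\cA$ contains the identity and is spanned by words with two non-parallel legs. For each $v\in V_\mu$ there is a primitive $\Theta\in\cF$ with $\Theta V=0$ and $\Theta\mu_0=v$.
\end{lm}
\begin{proof}
The orthogonal projection onto $V$ is a polynomial in $T$ divisible by $1-T$. So, by Lemma \ref{straight}, the algebra generated by $\cA$ and $T$ is closed under adjoints. Since $T$ normalizes $\cA$, the radical of $\cA$ generates a nilpotent ideal in it, which must be zero. Thus $\cA$ is semisimple.

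The words with two non-parallel legs span an ideal of $\cA$. By Lemma \ref{sector}(ii), this ideal annihilates no nonzero vector, so it contains the identity.

Let $\mathfrak g$ be the Lie algebra generated by the $\xi(\ell,\tau)$ on $V\oplus\C\mu_0$. Identify its elements that vanish on $V$ with their values at $\mu_0$. They form a $T$-invariant submodule $\mathfrak t\subset V$. The quotient $\mathfrak g/\mathfrak t$ acts faithfully and semisimply on $V$, so it is reductive. By Lemma \ref{sector}(ii) and semisimplicity, it has no invariants in $V/\mathfrak t$.

The first cohomology of a reductive Lie algebra with values in a semisimple module without invariants vanishes \cite[Theorem 10]{HS}. Apply this to the cocycle $\Theta\mapsto\Theta\mu_0$. There is a unique $v_0\in V/\mathfrak t$ with $\Theta\mu_0\equiv\Theta v_0$ for all $\Theta\in\mathfrak g$. Since $T$ normalizes $\mathfrak g$ and fixes $\mu_0$, it fixes $v_0$. So $v_0=0$, and $\mathfrak t\supset V_\mu$.
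\end{proof}

\begin{prop}\label{rational}
Two distinct frames at $0$ are linked.
\end{prop}
\begin{proof}
By Corollary \ref{first}, $\Om$ is not a triangle. It is not a rectangle either, so it has an obtuse vertex $P$. Take $f=a_P\in(1,2)$. Then $\si_{2-f}=0$, and $\si_f$ is nonzero on every frame at $P$.

Let $Q$ be the orthogonal projection of $\ell^2(Y^0)$ with kernel $\{v:\si_fgv=0\text{ for all }g\in\cG\}$. It commutes with $\cG$, and $Q\delta_y\neq0$ for every $y$. Suppose that no two frames at $0$ are linked. By Lemma \ref{sector}(i), $Q\mu_0$ is nonzero and finitely supported.

Choose finitely many words $p$, each with two non-parallel legs, that span $\cA$. Choose the elements $\Theta$ of Lemma \ref{pure} for a basis of $V_\mu$. Take $\theta$ as in Lemma \ref{genrat} for all refinements of the words occurring in $p$ and $p\Theta$. We also require that $\theta$ is not the direction of a leg, read in a frame of $Y^0$.

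For $b$ large and $\tau_0$ near $\theta$, identity \eqref{id} for $p\Theta$ gives $\si_f\cA XV_\mu=0$. The identity for $p$ then gives $\si_f\cA X\mu_0=0$. Using Lemma \ref{straight} and $\si_fT=e^{-2\pi if}\si_f$, we conclude that
\begin{equation}\label{kill}
X(b,\tau_0)\,Q(V_\mu+\C\mu_0)=0 .
\end{equation}

Let $v\ne0$ lie in $Q(V_\mu+\C\mu_0)$, with $Tv=\eta v$. By Lemma \ref{sector}(ii), there are angles $\tau_0$ arbitrarily near $\theta$ for which $v'=M(b,\tau_0)v\ne0$ for some $b$. Take the least such $b$; it tends to infinity as $\tau_0\to\theta$. The words hidden in the dots of \eqref{X} kill $v$. So \eqref{rot} and \eqref{kill} give
\[
(\eta^{-1}T+2+\eta T^{-1})\,v'=0,\qquad\text{that is,}\qquad Tv'=-\eta v' .
\]
Apply this first to $v=Q\mu_0$, which has $\eta=1$, and then to the resulting $v'$. We obtain a nonzero vector of $V$ fixed by $T$, a contradiction.
\end{proof}

\section{Polygons with an irrational angle}\label{sec:irr}

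Now let $\Om$ have an irrational vertex. Since the angles add up to a multiple of $\pi$, it has at least two. Let $P$ be an irrational vertex nearest to $0$, and put $\ell_0=|P|$, $\al=\al_P$ and $a=a_P$. Fix $N$ such that, for $t\in2N\al\Z$, the rotation $R_t$ is trivial at every vertex whose angle lies in $\Q\al$. Let $\Pi$ be the restriction to the frames at those vertices.

Declare $y$ and $y'$ {\it linked} if, for each $g\in\cG$, the frames $gy$ and $gy'$ are both at irrational vertices or both elsewhere. This relation is preserved by $\cG$, $R_t$ and $\iota$. Roll $y$ to an irrational vertex, and then along a fixed leg to another one. Every frame linked to $y$ must follow one of the finitely many legs of that length. So the classes have bounded size, and we have a linking.

\begin{lm}\label{generate}
Suppose that no two frames at $0$ are linked. Then, for every frame $y$ at an irrational vertex, $(1-T)\delta_y$ is a finite sum of vectors $p\,\Pi\,\xi(\ell_0,\tau)\mu$ with $p\in\cF$.
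\end{lm}
\begin{proof}
These sums form a space that is invariant under the letters and the rotations. By Lemma \ref{straight}, it is invariant under every $(1-T)g$.

By the minimality of $\ell_0$, we have
\[
v=\Pi\xi(\ell_0,0)\mu=(1-T)\sum c_i\delta_{y_i},\qquad c_i\ne0,
\]
where the $y_i$ are images of distinct frames at $0$ under $g(\ell_0,0)$. So no two $y_i$ are linked. Some $y_i$ is linked to no $Ty_j$; otherwise $y_j\sim T^ry_j$ for some $j$ and some $r>0$, and this class would be infinite. Roll $v$ so that this $y_i$ arrives at the prescribed vertex. We obtain a vector $v'$ and a frame $y'$ that is linked to no other frame in the support of $v'$.

Choose finitely many $g_j\in\cG$ that distinguish $y'$ from the other frames of the support. We may assume that their plane paths are not closed. Indeed, suppose that $g_j$ takes exactly one of two frames to an irrational vertex $P'$. Append a leg from $P'$ to another irrational vertex, with its angle changed by a large multiple of $2\al_{P'}$. This opens the path, and the other frame then does not arrive at a vertex.

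As a frame turns around a vertex, its image under $g_j^{-1}$ moves on finitely many circular arcs. So the image is at a vertex only finitely often.

Let $n_j$ be a large multiple of the orders of $T$ at the rational vertices. The operator $g_j^{-1}(1-T^{n_j})g_j$ kills the frames that $g_j$ does not take to an irrational vertex. It fixes the others, in any given finite set, up to frames that are not at vertices. Apply some of these operators to $v'$, choosing the $n_j$ in succession, and then apply $1-T$. We get $1-T$ applied to the part of $v'$ that passes all the chosen tests. Inclusion and exclusion yield $(1-T)\delta_{y'}$, and rotations yield the other frames at that vertex.
\end{proof}

General position will come from winding around irrational vertices. We use Laurent's theorem \cite{La}: the points of a finitely generated subgroup of $(\C^*)^n$ that lie on a subvariety are covered by finitely many translates of subtori contained in the subvariety. A property holds for {\it generic} $m\in\Z^r$ if it holds outside finitely many affine hyperplanes.

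\begin{lm}\label{genirr}
Divide the legs of a word into colours, so that the legs having the colour of the first one all have the same direction. Rotate the legs of colour $c$ by an angle $t_c(m)$ that is an affine function of $m\in\Z^r$. Assume that the points $(e^{it_c(m)})_c$ are Zariski dense in their torus.

There is $b_0$, independent of the functions $t_c$, such that for $b>b_0$ and $\tau_0=0$ the rotated word is in general position for generic $m$.
\end{lm}
\begin{proof}
Let $\epsilon$ be the least nonzero modulus of a sum of legs of one colour. Take $b>4C+C^2/\epsilon$.

For fixed $b$, the words of chains of length $b+C$ have finitely many sequences of lengths. Their unit directions, and the numbers $e^{it_c(m)}$, lie in one finitely generated group. After eliminating square roots, the equalities in (G1)--(G3) form finitely many algebraic systems in these variables.

Apply Laurent's theorem to each system. The translates that do not project onto the torus of the colours concern only non-generic $m$. So, for generic $m$, each solution lies on a translate of a one-parameter subgroup along which the equations persist. On it, every leg is multiplied by an integer power of a variable $\zeta$. We can arrange that the power for colour $c$ is $de_c$, where $d\ge1$ and the $e_c$ are distinct positive odd integers.

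Then $Y_j$ becomes a polynomial $P_j(\zeta)$ with constant term $b$, which is nonconstant for $j\ge1$. Write $P^*(\zeta)=\overline{P(1/\bar\zeta)}$. The zeros of $P_j$ lie outside the unit disc, and one of them has odd order, because $P_j$ has odd degree in $\zeta^d$. Also, $P_j$ and $P_{j-1}$ have no common zero. Hence neither $P_jP_j^*$ nor $P_jP_j^*P_{j-1}P_{j-1}^*$ is a square in $\C(\zeta)$.

For $j\ge2$, the function $\om_j$ thus has degree four over $\C(\zeta)$, while a weight has degree at most two. For $j=1$, an equality in (G1) would force $\ell_I=b+\ell_1>C$. This proves (G1). Condition (G3) holds because $P_n/P_n^*$ is not a monomial.

In (G2), let $P_j'(\zeta)$ be the sum of the legs of $I_j$. Divide it by a power of $\zeta$ so that the long leg is constant. The weight equation shows that $I_j$ is not terminal and that
\[
P_j'P_j'^*=P_jP_j^*,\qquad\ell_{I_j}=b+C_j\qquad(j\ge1).
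\]
The top coefficient of $P_jP_j^*$ has modulus at least $b\epsilon>C^2$. So one extreme coefficient of $P_j'$ is the one containing the long leg. Thus $P_j'$ is a polynomial in $\zeta$ or in $1/\zeta$ with a dominant constant term. Comparing zeros, we get $P_j'=\upsilon_jP_j$ or $P_j'=\upsilon_jP_j^*$, with $|\upsilon_j|=1$.

Let $\|\cdot\|$ be the sum of the moduli of the coefficients. For $j=1$ we have $\|P_1'\|=\ell_{I_1}$, which gives the conclusion of (G2) for $I_1$. For $j\ge2$ we have $\|P_j'-P_{j-1}'\|\le\ell_j$.

A passage between the forms $P$ and $P^*$ would cost at least $\|P_j-b\|+\|P_{j-1}-b\|$. This exceeds $\ell_j$, by the assumption on the first colour. Without such a passage, the cost is at least $\ell_j+(b-C)|\upsilon_j-\upsilon_{j-1}|$. So $\upsilon_j$ is constant and equality holds. This proves (G2).
\end{proof}

\begin{prop}\label{irrational}
Two distinct frames at $0$ are linked.
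\end{prop}
\begin{proof}
Suppose not. At each irrational vertex, fix one frame and an expression for it as in Lemma \ref{generate}. Let $P_1$ be another irrational vertex, and put $d_1=|P-P_1|$. Up to rotating their colours and changing angles by multiples of $2\pi$, the words used below and their refinements form a finite list determined by these data. Let $b_0$ be given by Lemma \ref{genirr} for this list.

\smallskip
{\it Step 1: the long leg.} Let $\ell(\theta)\le\infty$ be the distance from $P$, along the geodesic with direction $\theta$, to the first diffractive vertex. It is finite for a dense set of $\theta$. Otherwise an unfolded sector would contain arbitrarily large discs free of diffractive vertices, although $S$ has finite diameter.

Only finitely many $\theta$ have $\ell(\theta)\le b_0$, and $\ell(-\theta)=\ell(\theta)$. So there is $\theta$ with $\ell(\theta)<\infty$ and $\ell(\theta+2\pi j)>b_0$ for all $j\ge0$. Replace $\theta$ by the last of these directions at which $\ell$ is least. Put
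\[
b=\ell(\theta),\qquad X=X(b,0),\qquad y_0=(P,\theta+2\pi).
\]
By \eqref{X}, we have $X\delta_{y_0}=M(b,-2\pi)\delta_{y_0}$, and $X\delta_{T^jy_0}=0$ for $j\ge1$.

Let $P_*$ be the end of this leg. One of the numbers $f=a_{P_*}$ and $f=3a_{P_*}$ satisfies $f\notin\Z$ and $f\pm1\notin\Q a$. For this $f$,
\begin{equation}\label{nonzero}
\si_fX\delta_{y_0}\ne0 .
\end{equation}

\smallskip
{\it Step 2: a round trip.} Let $o$ and $o_1$ be the directions of the segment $PP_1$ at $P$ and at $P_1$. Put
\[
t_1=2N\al m_1,\qquad t_2=t_1+2N\al_{P_1}m_2,\qquad \tau_1=o-\theta-3\pi+t_1 .
\]
Let $A_1=\xi(d_1,\tau_1)$ and $y_1=(P_1,o_1-\tau_1)$. Then $A_1\delta_{y_1}=(1-T)\delta_{y_0}$. By \eqref{nonzero}, there is a largest $j\ge0$ with $\si_fXA_1\delta_{T^jy_1}\ne0$, and it is bounded independently of $m_1$. Put
\[
\tau_2=\tau_1-\pi-2\pi j+t_2-t_1,\qquad A_2=\xi(d_1,\tau_2),\qquad y_2=(P,o-\tau_2).
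\]
Then $A_2\delta_{y_2}=(1-T)\delta_{T^jy_1}$ and $y_2=R_{t_1-t_2}T^{j+1}y_0$. At $P$, the rotation $R_{t_1-t_2}$ is either trivial or, for generic $m_2$, moves this frame off any given finite set. Hence
\begin{equation}\label{trip}
\si_fXA_1A_2\delta_{y_2}\ne0,\qquad X\delta_{y_2}=0 .
\end{equation}

\smallskip
{\it Step 3: the commutators.} Let $w$ be one of $A_1$, $A_2$, $A_1A_2$, and let $B=\Ad(w)X$. Fix $c\in\{1,2\}$ and a frame $y$ at an irrational vertex $P'$. We claim that, for generic $(m_1,m_2)$,
\begin{equation}\label{claim}
\si_fB\,\delta_{T^iR_{-t_c}y}=0\qquad\text{for all }i\in\Z .
\end{equation}

Put $t_3=t_c+2N\al_{P'}m_3$. Rotate the fixed expression at $P'$ by $t_3$ plus a constant. This writes $(1-T)\delta_{T^iR_{-t_c}y}$ as a sum of terms $p\,\Pi\,\xi(\ell_0,\tau)\mu$. For each term, form the primitive element
\[
\Theta=\Ad(p)\,\xi(\ell_0,\tau+t),\qquad t=2N\al m_4 .
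\]
Give the legs of $A_1$, $A_2$, $p$ and $\xi(\ell_0,\tau+t)$ four different colours. By Lemma \ref{genirr}, identity \eqref{id} holds for $\Theta w$ for generic $m$. The exceptional set does not depend on $i$, because changing $i$ changes angles by multiples of $2\pi$.

Fix generic $m_1,m_2,m_3$, and let $m_4$ vary. The factor $\xi(\ell_0,\tau+t)=R_{-t}\xi(\ell_0,\tau)R_t$ occurs once in each product in $[\Theta,B]$. For large $m_4$, a rotation $R_{\pm t}$ standing between two letters can be replaced by $\Pi$. So, by \eqref{rot}, a product depends on $t$ through $e^{-it}$ if this factor acts first, through $e^{ift}$ if it acts last, and not at all otherwise. In the second term of \eqref{id} the corresponding factors are $e^{it}$, $e^{i(f-2)t}$ and $1$.

None of the numbers $1$, $2$, $f\pm1$ lies in $\Q a$. Hence the character $e^{-it}$ of $2N\al\Z$ differs from all the others, and its coefficient vanishes:
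\[
\si_fB\,p\,\Pi\,\xi(\ell_0,\tau)\mu=0 .
\]
Summing over the terms, we see that $\si_fB$ is constant along the $T$-orbit of $R_{-t_c}y$. The orbit is infinite and $\si_fB$ is finitely supported. This proves \eqref{claim}.

\smallskip
{\it Step 4: conclusion.} Apply to $\delta_{y_2}$ the identity
\[
A_1A_2X=XA_1A_2+[A_1,X]A_2+[A_2,X]A_1+[A_1,[A_2,X]],
\]
and then apply $\si_f$. The vectors $A_2\delta_{y_2}$ and $\delta_{y_2}$ are supported in $R_{-t_2}F$, and $A_1\delta_{y_2}$ in $R_{-t_1}F$, where $F$ is a fixed finite union of $T$-orbits.

For generic $(m_1,m_2)$, the parts of these vectors at irrational vertices contribute nothing to the last three terms, by \eqref{claim}. At rational vertices the orbits are finite. There, after enlarging $F$, the form $\si_f[A_c,X]$ is supported in $F\cup R_{-t_c}F$. For generic $(m_1,m_2)$ this set misses $R_{-t_{c'}}F$, where $c'\ne c$. So the last three terms vanish, and
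\[
\si_fXA_1A_2\delta_{y_2}=\si_fA_1A_2X\delta_{y_2}.
\]
This contradicts \eqref{trip}.
\end{proof}

Together with Propositions \ref{lattice}, \ref{hidden} and \ref{rational}, this completes the proof of Theorem \ref{main}.

\begin{thebibliography}{BMS}

\bibitem[AM]{AM} G. Alessandrini, R. Magnanini, {\em The index of isolated critical points and solutions of elliptic equations in the plane}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 19 (1992), 567--589.
\bibitem[AW]{AW} P. Apisa, A. Wright, {\em Marked points on translation surfaces}, Geom. Topol. 25 (2021), 2913--2961.
\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, Real Algebraic Geometry, Springer, 1998.
\bibitem[BL]{BL} H. J. Brascamp, E. H. Lieb, {\em On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.
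\bibitem[BMS]{BMS} L. Brasco, R. Magnanini, P. Salani, {\em The location of the hot spot in a grounded convex conductor}, Indiana Univ. Math. J. 60 (2011), 633--659.
\bibitem[CV]{CV} S. Cecotti, C. Vafa, {\em On classification of $N=2$ supersymmetric theories}, Comm. Math. Phys. 158 (1993), 569--644.
\bibitem[CS]{CS} M. Chamberland, D. Siegel, {\em Convex domains with stationary hot spots}, Math. Methods Appl. Sci. 20 (1997), 1163--1169.
\bibitem[DK]{DK} H. Delfs, M. Knebusch, Locally Semialgebraic Spaces, Lecture Notes in Math. 1173, Springer, 1985.
\bibitem[GW]{GW} R. Gulliver, N. B. Willms, {\em A conjectured heat flow problem}, Solutions, SIAM Review 37 (1995), 100--104.
\bibitem[HT]{HT} J. H. Hannay, A. Thain, {\em Exact scattering theory for any straight reflectors in two dimensions}, J. Phys. A 36 (2003), 4063--4080.
\bibitem[HS]{HS} G. Hochschild, J.-P. Serre, {\em Cohomology of Lie algebras}, Ann. of Math. 57 (1953), 591--603.
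\bibitem[Ka]{Ka} B. Kawohl, {\em A conjectured heat flow problem}, Solutions, SIAM Review 37 (1995), 104--105.
\bibitem[Kl]{Kl} M. S. Klamkin, {\em A conjectured heat flow problem}, Problems, SIAM Review 36 (1994), 107.
\bibitem[La]{La} M. Laurent, {\em \'Equations diophantiennes exponentielles}, Invent. Math. 78 (1984), 299--327.
\bibitem[LR]{LR} M. Loday-Richaud, P. Remy, {\em Resurgence, Stokes phenomenon and alien derivatives for level-one linear differential systems}, J. Differential Equations 250 (2011), 1591--1630.
\bibitem[Ma]{Ma} R. Magnanini, {\em An introduction to the study of critical points of solutions of elliptic and parabolic equations}, Rend. Istit. Mat. Univ. Trieste 48 (2016), 121--166.
\bibitem[MS1]{MS1} R. Magnanini, S. Sakaguchi, {\em On heat conductors with a stationary hot spot}, Ann. Mat. Pura Appl. 183 (2004), 1--23.
\bibitem[MS2]{MS2} R. Magnanini, S. Sakaguchi, {\em Polygonal heat conductors with a stationary hot spot}, J. Anal. Math. 105 (2008), 1--18.
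\bibitem[Mo]{Mo} M. M\"oller, {\em Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math. 165 (2006), 633--649.
\bibitem[PS]{PS} M. van der Put, M. F. Singer, Galois Theory of Linear Differential Equations, Springer, 2003.
\bibitem[Sa]{Sa} D. Sauzin, {\em Introduction to 1-summability and resurgence}, arXiv:1405.0356.

\end{thebibliography}
\end{document}
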